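\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand\R{\mathbb{R}}
\newcommand\Sp{\mathbb{S}^{n-1}}
\newcommand\E{\mathcal{E}}
\newcommand\calT{\mathcal{T}}
\newcommand\calN{\mathcal{N}}
\newcommand\calL{\mathcal{L}}
\newcommand\one{\mathbf{1}}
\newcommand\les{\lesssim}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[End-line restriction for hyperbolic paraboloids]{End-line restriction estimates for hyperbolic paraboloids in all dimensions and the role of energy estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the elliptic paraboloid in $\R^{n+1}$, the sharp bilinear restriction estimate yields the scale invariant linear estimates for all $p>\frac{2(n+3)}{n+1}$. When the principal curvatures take both signs, the bilinear estimate needs an extra separation condition, and the linear result was known only for $n=2$. We prove it for every $n\geq3$ and every signature. The proof adapts the method of wave tables and energy estimates, with uniform transversality replaced by transversality on average.
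\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a real, symmetric, invertible $n\times n$ matrix and let $Q(\xi)=\xi\cdot A\xi$. The graph $S=\{(\xi,\frac12Q(\xi)):\xi\in\R^n\}$ is an elliptic paraboloid if $Q$ is definite, and a hyperbolic paraboloid otherwise. Its extension operator is
\[
\E f(x,t)=\int_{\R^n}e^{i(x\cdot\xi+\frac t2Q(\xi))}f(\xi)\,d\xi ,
\]
and the restriction problem asks for which exponents
\begin{equation}\label{LE}
\|\E f\|_{L^p(\R^{n+1})}\leq C\|f\|_{L^q(\R^n)}.
\end{equation}
Scaling forces $(p,q)$ to lie on the \emph{end-line}
\begin{equation}\label{line}
p=\frac{n+2}{n}\,q'.
\end{equation}
The restriction conjecture predicts \eqref{LE} on this line for all $p>\frac{2(n+1)}n$, whatever the signature of $Q$. Strichartz \cite{Str} proved it for $q=2$, and hence for $p\geq\frac{2(n+2)}n$. For $f$ supported in a ball one may also consider $p>\frac{n+2}nq'$. Such estimates follow from the end-line ones by H\"older's inequality, but interpolating with them never leads back to the end-line.

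For definite $Q$, the bilinear estimate of Tao \cite{Tao-BP} and the Whitney decomposition of Tao, Vargas and Vega \cite{TVV} give \eqref{LE} on the end-line for
\[
p>p_1:=\frac{2(n+3)}{n+1}.
\]
The definite case has since advanced much further; see \cite{Wa} and the recent announcement \cite{OA}.

For indefinite $Q$, Lee \cite{Lee} and Vargas \cite{Va} showed that the bilinear estimate holds when the frequencies of the two waves satisfy $|Q(\xi-\eta)|\gtrsim1$, and that $|\xi-\eta|\gtrsim1$ is not enough. Bejenaru \cite{Be} expressed such conditions, for general hypersurfaces, in terms of the shape operator. If $n=2$ the null cone of $Q$ is a pair of lines, and a Whitney decomposition is available in each null direction separately. In this way \cite{Lee,Va} reached $p>p_1=\frac{10}3$ off the end-line, and Stovall \cite{Sto} reached the end-line; see also \cite{Kim}. Smaller values of $p$, off the end-line, are treated in \cite{CL,BMV,DW}. Very recently Craig and Stovall \cite{CS} obtained end-line estimates for more general hyperbolic surfaces in $\R^3$.

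For $n\geq3$ there is a continuum of null directions and the product structure is lost. The known results lie off the end-line. Barron \cite{Ba} obtained $L^p\to L^p$ estimates in the range $p>p_1$, except when $Q$ has equally many positive and negative eigenvalues; see also \cite{BG}. Hickman and Iliopoulou \cite{HI} obtained a range which improves with the signature, and which is the Strichartz range in that exceptional case. Kakeya type arguments going back to \cite{Bo} give some gain for bounded $f$. To our knowledge, no end-line estimate with $p<\frac{2(n+2)}n$ was known for any indefinite form in three or more variables.

Our main result gives the whole bilinear range.

\begin{theo}\label{mainT}
Let $n\geq3$ and let $Q$ be a nondegenerate quadratic form on $\R^n$, of any signature. If $\frac{2(n+3)}{n+1}<p<\infty$ and $p=\frac{n+2}nq'$, then \eqref{LE} holds.
\end{theo}

\begin{corol}\label{corT}
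Let $n\geq3$, $\frac{2(n+3)}{n+1}<p<\infty$ and $p\geq\frac{n+2}nq'$. Then \eqref{LE} holds for $f$ supported in the unit ball. In particular it holds with $q=p$, for every signature.
\end{corol}

For definite $Q$ these statements are not new. We make no claim for $p\leq p_1$, so the full conjecture is not settled here.

The method comes from Bejenaru's proof of the bilinear estimate in \cite{Be}, which builds on Wolff \cite{Wo} and on the wave tables of Tao \cite{Tao-BW}. There a wave is reorganized into a table, with weights given by energies. The Cauchy--Schwarz inequality is applied with these weights, and their sum is controlled by an energy estimate across a cone of normals. We follow this plan, with three changes.

\textbf{Transversality on average.} In \cite{Be} the curvature condition makes every wave cross every relevant cone at a uniform rate. For a hyperbolic paraboloid some waves are tangent to these cones. In the linear problem, however, one may assume $|f|\leq\one_\Omega$, and then few triples of frequencies are nearly tangent. This is Lemma \ref{LT}.

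\textbf{The table.} The entries of our table are sorted by the energy which they carry along a given family of cones. Entries with large energy satisfy a worse estimate. The total loss is bounded by a second energy estimate, for the two-particle wave $u(x,t)u(y,t)$. Its form is suggested by the interaction Morawetz and bilinear virial estimates of \cite{CKSTT,PV}.

\textbf{Plane waves instead of wave packets.} Wave packets require a Euclidean structure. The end-line estimate is invariant under the noncompact group $O(Q)$, so there is no preferred one. We use an exact decomposition into plane waves instead. Induction on scales is replaced by a $TT^*$ argument on a level set.

The rest of this section explains the geometry and fixes notation. Section \ref{SR} reduces the theorem to an estimate for pairs of separated time intervals. Section \ref{SE} contains the two energy estimates, and Section \ref{SP} the plane wave decomposition. In Section \ref{ST} we build the table and finish the proof.

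\subsection{Reading the geometry}
A linear change of variables allows us to assume, from now on, that $A$ is diagonal with entries $\pm1$. In particular $A$ is orthogonal.

A wave of frequency $\xi$ moves with velocity $-A\xi$. Two frequencies $\xi$ and $\omega$ contribute to $|\E f|^2$ at the space-time frequency $h=(\xi-\omega,\frac12Q(\xi)-\frac12Q(\omega))$. The normals to $S$ along $S\cap(S+h)$ generate the cone used in \cite{Be}, which in our case lies in a hyperplane. A wave of frequency $\eta$ crosses this hyperplane at the rate
\begin{equation}\label{Delta}
\Delta(\xi,\eta,\omega)=(\xi-\eta)\cdot A(\xi-\omega).
\end{equation}
When $\eta=\omega$ this is $Q(\xi-\omega)$, the quantity which must be bounded below in the bilinear theory. We will need only the following.

\begin{lema}\label{LT}
If $n\geq3$, $|\Omega|=1$ and $T\geq2$, then
\[
\int_{\Omega^3}\min\big(T,|\Delta(\xi,\eta,\omega)|^{-1}\big)\,d\xi\, d\eta\, d\omega\les\log T .
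\]
\end{lema}

\begin{proof}
Fix $\xi$. The sets $X=\xi-\Omega$ and $Y=A(\xi-\Omega)$ have measure one. The Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\Big|\int_X\int_Ye^{isx\cdot y}\,dy\,dx\Big|\les\min(1,|s|^{-n/2}),
\]
which is integrable in $s\in\R$. If $\phi\geq\one_{[-1,1]}$ is a Schwartz function, then
\[
|\{(x,y)\in X\times Y:|x\cdot y|\leq\epsilon\}|\leq\frac{\epsilon}{2\pi}\int\hat\phi(\epsilon s)\int_X\int_Ye^{isx\cdot y}\,dy\,dx\,ds\les\epsilon .
\]
Hence the integral in the statement is $\les\int_0^T\min(1,\tau^{-1})\,d\tau$.
\end{proof}

\subsection{Notation}
We write $X\les Y$ for $X\leq CY$, with $C$ depending only on $n$ and, where it occurs, on $p$. Points of $\R^{n+1}$ are denoted by $z=(x,t)$, and $\hat\phi(k)=\int e^{-ik\cdot x}\phi(x)\,dx$. For $E\subset\R^{n+1}$ and an interval $I$ we put $E_I=E\cap(\R^n\times I)$.

We fix two smooth functions $\beta,\gamma:\R\to[0,1]$. The function $\beta$ equals $1$ on $[1,8]$ and is supported in $[\frac12,9]$. The function $\gamma$ equals $1$ on $[\frac15,10]$ and is supported in $[\frac18,11]$.

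\section{Restating the problem}\label{SR}

\subsection{Level sets of free waves}
In the rest of the paper $\Omega\subset\R^n$ is a bounded measurable set, and
\[
|\Omega|=1,\qquad|f|\leq\one_\Omega,\qquad u=\E f .
\]
Let $U(t)$ be the unitary group with Fourier multiplier $e^{\frac{it}2Q(\xi)}$. Then $u$ is smooth, $u(t)=U(t)u(0)$, $|u|\leq1$ and $\|u(t)\|_{L^2}\les1$.

\begin{prop}\label{levelP}
For $0<\lambda<1$,
\[
|\{\lambda<|u|\leq2\lambda\}|\les\lambda^{-p_1}\log^2(2/\lambda).
\]
\end{prop}

Let us see how Theorem \ref{mainT} follows. Summing over dyadic levels gives $\|u\|_{L^{p,\infty}}\les1$ for every $p>p_1$. By scaling and \eqref{line},
\[
\|\E f\|_{L^{p,\infty}}\les|\Omega|^{1/q}\qquad\text{whenever }|f|\leq\one_\Omega ,
\]
first for bounded $\Omega$ of any measure, and then by Fatou's lemma for all $\Omega$ of finite measure. These are restricted weak type estimates on an open segment in the $(\frac1q,\frac1p)$ plane. On this segment $q<p$, because $p_1>\frac{2(n+1)}n$. The Marcinkiewicz interpolation theorem \cite[Chapter V, Theorem 3.15]{SW} gives \eqref{LE}. Corollary \ref{corT} follows by H\"older's inequality.

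\subsection{Pairs of time intervals}
For $R>0$ we write $I\sim_RJ$ if $I=[jR,(j+1)R)$ for some integer $j$, and $J=I+2R$ or $J=I+3R$. Then
\begin{equation}\label{sep}
R\leq t-s\leq4R\qquad(s\in I,\ t\in J).
\end{equation}
Given a bounded measurable set $E\subset\R^{n+1}$, let $H=\one_Eu$ and define
\[
u_I(t)=\int_IU(t-s)H(s)\,ds .
\]
The main estimate of the paper is the following.

\begin{prop}\label{keyP}
Let $R\geq1$ and $T\geq2$, and let $\calT\subset\R$ be a measurable set with $|\calT|\leq T$. Assume that $E\subset\R^n\times\calT$ and that $|u|\geq\lambda>0$ on $E$. Then
\begin{equation}\label{keyE}
\sum_{I\sim_RJ}\int_{E_J}|u_I|\,dz\les\lambda^{-2}R^{1-\frac n2}|E|^{\frac12}\log^{\frac52}(RT).
\end{equation}
\end{prop}

We now deduce Proposition \ref{levelP}. Let $a(t)=|\{x:\lambda<|u(x,t)|\leq2\lambda\}|$. For every signature we have $\|U(t)\|_{L^1\to L^\infty}\les|t|^{-n/2}$. Since $n\geq3$, the endpoint Strichartz estimate \cite[Theorem 1.2]{KT} gives $\|u\|_{L^2_tL^{2n/(n-2)}_x}\les1$, and therefore
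\[
\int a(t)^{1-\frac2n}\,dt\les\lambda^{-2}.
\]
Put $\calT=\{t:a(t)\geq1\}$. Then $|\calT|\leq T:=C\lambda^{-2}$, with $C\geq2$, and $\int_{\R\setminus\calT}a\,dt\les\lambda^{-2}$. So it suffices to bound the measure of an arbitrary bounded measurable set
\[
E\subset\{\lambda<|u|\leq2\lambda\}\cap(\R^n\times\calT).
\]

Let $X=\lambda^2|E|$ and $R_0=\lambda^{-\frac4{n+1}}\geq1$. We have $X\leq\int\langle U(t)u(0),H(t)\rangle\,dt$, so
\begin{equation}\label{TT}
X^2\les\Big\|\int U(-t)H(t)\,dt\Big\|_{L^2}^2=2\operatorname{Re}\iint_{s<t}\langle U(t-s)H(s),H(t)\rangle\,ds\,dt .
\end{equation}
By the Whitney decomposition, $\{s<t\}$ is the disjoint union of a subset of $\{|t-s|\leq2R_0\}$ and of some of the squares $I\times J$ with $I\sim_RJ$ and $R=2^jR_0$, $j\geq0$. Since $U$ is unitary, the first set contributes
\[
\les R_0\|H\|_{L^2}^2\les R_0X
\]
to \eqref{TT}. A square $I\times J$ contributes $\les\lambda\int_{E_J}|u_I|$. We apply \eqref{keyE} and sum over $R$, which is possible because $n\geq3$. With $\ell=\log(2/\lambda)$ we obtain
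\[
X^2\les R_0X+\lambda^{-2}R_0^{1-\frac n2}\ell^{\frac52}X^{\frac12}=R_0X+R_0^{\frac32}\ell^{\frac52}X^{\frac12}.
\]
As $X$ is finite, $X\les R_0\ell^{5/3}$. Thus $|E|\les\lambda^{-2-\frac4{n+1}}\ell^2=\lambda^{-p_1}\ell^2$, which proves Proposition \ref{levelP}.

\section{Energy estimates}\label{SE}

\subsection{Energy across hyperplanes}
The first estimate corresponds to the energy estimate across a neighborhood of a cone in \cite[Section 3]{Be}. In place of transversality we assume that the wave has little mass in thin slabs of frequencies.

\begin{lema}\label{LE1}
Let $R,\rho,L>0$ and $\theta\in\Sp$. Let $v=\E g$, where $g$ has compact support, $\|g\|_{L^2}\leq1$, and
\begin{equation}\label{slab}
\int_{\{\eta\cdot A\theta\in B\}}|g(\eta)|^2\,d\eta\leq\frac LR\qquad\text{for every interval $B$ of length }\frac1{R\rho}.
\end{equation}
Let $h\in L^2([\rho,2\rho])$, let $\sigma$ be a real measurable function, and let
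\begin{equation}\label{wform}
w(x,t)=\int_\rho^{2\rho}h(r)e^{i(r\theta\cdot x+t\sigma(r))}\,dr .
\end{equation}
Then for every interval $J$ of length $R$,
\[
\int_J\int_{\R^n}|v|^2|w|^2\,dx\,dt\les L\rho\log\Big(2+\frac RL\Big)\|h\|_{L^2}^2 .
\]
\end{lema}

\begin{proof}
Choose a Schwartz function $\chi\geq\one_J$ such that $\hat\chi$ is supported in $[-\frac1R,\frac1R]$ and $|\hat\chi|\les R$. For $a,\tau\in\R$ define
\begin{align*}
K(a,\tau)&=\iint\chi(t)|v(x,t)|^2e^{i(a\theta\cdot x+t\tau)}\,dx\,dt\\
&=(2\pi)^n\int g(\eta)\overline{g(\eta+a\theta)}\,\hat\chi\big(a\,\eta\cdot A\theta+\tfrac12a^2Q(\theta)-\tau\big)\,d\eta .
\end{align*}
Let $0<|a|\leq\rho$. On the support of the last integrand, each of $\eta\cdot A\theta$ and $(\eta+a\theta)\cdot A\theta$ lies in a fixed interval of length $\frac2{R|a|}$. Such an interval is covered by $\les\rho/|a|$ intervals of length $\frac1{R\rho}$. By the Cauchy--Schwarz inequality and \eqref{slab},
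\[
|K(a,\tau)|\les\min\Big(R,\frac{L\rho}{|a|}\Big).
\]
The integral of the right side over $|a|\leq\rho$ is $\les L\rho\log(2+R/L)$. Since
\[
\iint\chi|v|^2|w|^2\,dx\,dt=\iint h(r)\overline{h(r')}K\big(r-r',\sigma(r)-\sigma(r')\big)\,dr\,dr',
\]
Schur's test completes the proof.
\end{proof}

\subsection{Energy of two particles}
For $\Psi\in L^2(\R^n\times\R^n)$ and $\omega\in\R^n$ define the nonnegative quadratic form
\[
\calN_\omega(\Psi)=\int_{\R^n}\int_{\Sp}\int_0^\infty\int_\R\frac{\big|\int\gamma(b/\rho)\Psi(y+be,y)e^{-ib\mu}\,db\big|^2}{1+\rho^2(\mu-\omega\cdot e)^2}\,d\mu\,\rho^{n-2}d\rho\,de\,dy .
\]
Informally, this is the mass of the pairs of particles with positions $x,y$ and frequencies $\xi,\eta$ such that $|(x-y)\cdot(\xi-\omega)|\les1$. Along the flow, $(x-y)\cdot(\xi-\omega)$ changes at the rate $-\Delta(\xi,\eta,\omega)$. This explains the next estimate.

\begin{lema}\label{LE2}
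If $T\geq2$ and $|\calT|\leq T$, then
\[
\int_\Omega\int_\calT\calN_\omega\big(u(t)\otimes u(t)\big)\,dt\,d\omega\les\log T .
\]
\end{lema}

\begin{proof}
We first compute $\calN_\omega$. Expand the square and use
\[
\int_\R\frac{e^{-i(b-b')\mu}}{1+\rho^2(\mu-\omega\cdot e)^2}\,d\mu=\frac\pi\rho\,e^{-|b-b'|/\rho}e^{-i(b-b')\omega\cdot e}.
\]
By homogeneity, for $b,b'>0$,
\[
\pi\int_0^\infty\gamma(b/\rho)\gamma(b'/\rho)e^{-|b-b'|/\rho}\rho^{n-3}\,d\rho=b^{n-2}c(b'/b),
\]
where $c\geq0$ is bounded and has compact support in $(0,\infty)$. Substitute $b'=ab$ and $x=be$. With $\tilde\Psi(x,y)=e^{-ix\cdot\omega}\Psi(y+x,y)$ we find
\begin{equation}\label{Nform}
\calN_\omega(\Psi)=\int_0^\infty c(a)\iint\tilde\Psi(x,y)\overline{\tilde\Psi(ax,y)}\,dx\,dy\,da .
\end{equation}
This integral converges absolutely, which justifies the computation, and
\begin{equation}\label{Ntriv}
\calN_\omega(\Psi)\les\|\Psi\|_{L^2}^2 .
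\end{equation}

For a bounded, compactly supported function $F$ let
\[
\Psi_F(t)(x,y)=\iint e^{i(x\cdot\xi+y\cdot\eta+\frac t2(Q(\xi)+Q(\eta)))}F(\xi,\eta)\,d\xi\, d\eta .
\]
We claim that if $F$ vanishes wherever $\Delta(\xi,\eta,\omega)=0$, then
\begin{equation}\label{Kato}
\int_\R\calN_\omega(\Psi_F(t))\,dt\les\iint\frac{|F(\xi,\eta)|^2}{|\Delta(\xi,\eta,\omega)|}\,d\xi\, d\eta .
\end{equation}
The proof uses the change of variables familiar from local smoothing estimates, as in \cite{KPV}. The frequencies dual to the variables of $\tilde\Psi$ are $\zeta=\xi-\omega$ and $P=\xi+\eta$. Write $\zeta=re$ with $r>0$ and $e\in\Sp$. For fixed $e$ and $P$ put
\[
g(r)=F(\xi,\eta),\qquad\phi(r)=\tfrac12\big(Q(\xi)+Q(\eta)\big),\qquad\text{where }\xi=\omega+re,\ \eta=P-\xi .
\]
Then $\phi$ is a polynomial of degree at most two, and
\begin{equation}\label{phider}
r\phi'(r)=\Delta(\xi,\eta,\omega).
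\end{equation}
Apply Plancherel's theorem in \eqref{Nform} and set $r'=ar$. This gives
\[
\calN_\omega(\Psi_F(t))=(2\pi)^{2n}\iint\!\iint c(r'/r)\,g(r')\overline{g(r)}\,e^{it(\phi(r')-\phi(r))}r^{n-2}\,dr\,dr'\,de\,dP .
\]
We integrate in $t$ against $e^{-\epsilon|t|}$. The exponential is then replaced by $k_\epsilon(\phi(r')-\phi(r))$, where $k_\epsilon(\tau)=2\epsilon/(\epsilon^2+\tau^2)$.

Where $g(r)g(r')\neq0$, both $\phi'(r)$ and $\phi'(r')$ are nonzero, and
\[
2|g(r)g(r')|\leq|g(r)|^2\frac{|\phi'(r')|}{|\phi'(r)|}+|g(r')|^2\frac{|\phi'(r)|}{|\phi'(r')|}.
\]
The function $\phi$ is monotone on each of at most two intervals, so
\[
\int k_\epsilon(\phi(r')-\phi(r))|\phi'(r')|\,dr'\leq4\pi .
\]
Also $r$ and $r'$ are comparable on the support of $c(r'/r)$. Therefore
\[
\int e^{-\epsilon|t|}\calN_\omega(\Psi_F(t))\,dt\les\iiint\frac{|g(r)|^2}{|r\phi'(r)|}\,r^{n-1}dr\,de\,dP .
\]
Letting $\epsilon\to0$ and using \eqref{phider}, we obtain \eqref{Kato}.

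Finally, split $f\otimes f=F_1+F_2$, where $F_1$ is the part on which $|\Delta(\xi,\eta,\omega)|\leq1/T$. Since $\calN_\omega$ is a nonnegative quadratic form,
\[
\calN_\omega(u(t)\otimes u(t))\leq2\calN_\omega(\Psi_{F_1}(t))+2\calN_\omega(\Psi_{F_2}(t)).
\]
We use \eqref{Ntriv} for the first term and \eqref{Kato} for the second, and get
\[
\int_\calT\calN_\omega(u(t)\otimes u(t))\,dt\les\int_{\Omega^2}\min\big(T,|\Delta(\xi,\eta,\omega)|^{-1}\big)\,d\xi\, d\eta .
\]
It remains to integrate over $\omega\in\Omega$ and apply Lemma \ref{LT}.
\end{proof}

\section{Plane waves}\label{SP}

We begin with the idea. The wave $u_I$ is generated by the product $\one_Eu$. A Fourier mode $e^{ik\cdot x}$ of $\one_E$ acts on $u$ as a Galilean boost, so its contribution at a later time is a translate of $u$ in the direction $Ak$. All modes with $k$ on one ray therefore see $u$ along the same line. Expanding $u$ on that line separates the two factors.

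Fix $R>0$. For $\theta\in\Sp$ we always write
\[
e=-A\theta .
\]
The map $\theta\mapsto e$ preserves the measure on the sphere. For $\rho>0$ and $\nu\in\R$ define
\[
\Phi_{\theta,\rho,\nu}(x,t)=\frac1{2\pi}\int\beta\Big(\frac b{R\rho}\Big)u(x-be,t)e^{-ib\nu}\,db .
\]
By Plancherel's theorem,
\begin{equation}\label{Phi2}
\int|\Phi_{\theta,\rho,\nu}(x,t)|^2\,d\nu=\frac1{2\pi}\int\beta\Big(\frac b{R\rho}\Big)^2|u(x-be,t)|^2\,db .
\end{equation}

\begin{lema}\label{LP}
Let $I\sim_RJ$. There are functions $w^I_{\theta,\rho,\nu}$ of the form \eqref{wform}, with amplitudes $h^I_{\theta,\rho,\nu}$, such that
\begin{equation}\label{dec}
|u_I(z)|\les\int_{\Sp}\int_0^\infty\int_\R|\Phi_{\theta,\rho,\nu}(z)|\,|w^I_{\theta,\rho,\nu}(z)|\,d\nu\,\frac{d\rho}\rho\,d\theta
\end{equation}
for almost every $z\in\R^n\times J$, and
\begin{equation}\label{hmass}
\int_{\Sp}\int_0^\infty\int_\R\rho^{2-n}\|h^I_{\theta,\rho,\nu}\|_{L^2}^2\,d\nu\,\frac{d\rho}\rho\,d\theta\les|E_I| .
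\end{equation}
\end{lema}

\begin{proof}
Let $G(k,s)$ be the Fourier transform of $\one_E(\cdot,s)$ in the space variable. The Galilean identity
\[
U(\tau)[e^{ik\cdot x}\phi](x)=e^{ik\cdot x+\frac{i\tau}2Q(k)}(U(\tau)\phi)(x+\tau Ak)
\]
gives, for $t\in J$,
\begin{equation}\label{gal}
u_I(x,t)=(2\pi)^{-n}\int_I\int_{\R^n}G(k,s)e^{ik\cdot x+\frac i2(t-s)Q(k)}u\big(x+(t-s)Ak,t\big)\,dk\,ds .
\end{equation}
To justify this, fix $s$ and approximate $\one_E(\cdot,s)$ in $L^2$ by Schwartz functions, using that $u(s)\in L^\infty$ and $u(t)\in L^2$. The integral in \eqref{gal} converges absolutely, by \eqref{sep} and the Cauchy--Schwarz inequality in $k$.

Write $k=r\theta$ and insert the identity $1=\frac1{\log2}\int_0^\infty\one_{[\rho,2\rho]}(r)\frac{d\rho}\rho$. If $r\in[\rho,2\rho]$, then $b=(t-s)r$ lies in $[R\rho,8R\rho]$ by \eqref{sep}. There $\beta(b/(R\rho))=1$, so Fourier inversion gives
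\[
u\big(x+(t-s)rA\theta,t\big)=u(x-be,t)=\int\Phi_{\theta,\rho,\nu}(x,t)e^{i(t-s)r\nu}\,d\nu .
\]
Set
\[
\sigma(r)=r\nu+\tfrac12r^2Q(\theta),\qquad h^I_{\theta,\rho,\nu}(r)=r^{n-1}\int_IG(r\theta,s)e^{-is\sigma(r)}\,ds\quad(\rho\leq r\leq2\rho),
\]
and define $w^I_{\theta,\rho,\nu}$ by \eqref{wform}. For fixed $\theta,\rho,z$ the function $\nu\mapsto\Phi_{\theta,\rho,\nu}(z)$ is Schwartz, and $G$ is bounded. So we may take the $\nu$ integral outside the integrals in $r$ and $s$. This yields \eqref{dec}.

For fixed $r$, Plancherel's theorem in $\nu$ gives
\[
\int|h^I_{\theta,\rho,\nu}(r)|^2\,d\nu=2\pi r^{2n-3}\int_I|G(r\theta,s)|^2\,ds .
\]
Hence the left side of \eqref{hmass} is
\[
\les\int_I\int_{\Sp}\int_0^\infty|G(r\theta,s)|^2r^{n-1}\,dr\,d\theta\,ds=(2\pi)^n|E_I| .\qedhere
\]
\end{proof}

\section{Table construction and the main argument}\label{ST}

Fix $R$, $T$ and $\calT$ as in Proposition \ref{keyP}. Let $\calL$ be the set of integer powers of two in $[\frac1{2T},2R]$, so that $\#\calL\les\log(RT)$. For each $\theta$ and $\rho$ we split $u$ into a table indexed by $\calL$. The entry with index $L$ satisfies Lemma \ref{LE1} with a loss of $L$, and these losses are small on average.

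\begin{prop}\label{tableP}
For every $\theta\in\Sp$ and $\rho>0$ there is a decomposition
\[
u=\sum_{L\in\calL}u^{(L)}_{\theta,\rho},\qquad u^{(L)}_{\theta,\rho}=\E f^{(L)}_{\theta,\rho},\qquad|f^{(L)}_{\theta,\rho}|\leq|f| ,
\]
depending measurably on $(\theta,\rho)$, with the following properties. For every interval $B$ of length $\frac1{R\rho}$,
\begin{equation}\label{tab1}
\int_{\{\eta\cdot e\in B\}}|f^{(L)}_{\theta,\rho}(\eta)|^2\,d\eta\les\frac LR .
\end{equation}
Moreover,
\begin{equation}\label{tab2}
\mathcal M:=\int_{\R^n\times\calT}\int_{\Sp}\int_0^\infty\int_\R(R\rho)^{n-1}\sum_{L\in\calL}L\,|u^{(L)}_{\theta,\rho}(z)|^2|\Phi_{\theta,\rho,\nu}(z)|^2\,d\nu\,\frac{d\rho}\rho\,d\theta\,dz\les R\log T .
\end{equation}
\end{prop}

\begin{proof}
Fix $\theta$ and $\rho$, and drop them from the notation. Define the weight
\begin{equation}\label{weight}
m(\mu)=\frac1T+R\int_\Omega\frac{d\omega}{1+(R\rho)^2(\mu-\omega\cdot e)^2},\qquad\mu\in\R .
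\end{equation}
It satisfies $\frac1T\leq m\leq2R$ and
\begin{equation}\label{slow}
m(\mu)\leq2\big(1+(R\rho)^2|\mu-\mu'|^2\big)m(\mu').
\end{equation}
The sets $Z_L=\{L\leq m<2L\}$, $L\in\calL$, partition $\R$. Choose a Schwartz function $\psi\geq0$ with $\int\psi=1$ and with $\hat\psi$ supported in $[-\frac14,\frac14]$. Put
\[
\psi_L(\mu)=\int_{Z_L}R\rho\,\psi\big(R\rho(\mu-\mu')\big)\,d\mu',\qquad f^{(L)}(\eta)=\psi_L(\eta\cdot e)f(\eta).
\]
Then $0\leq\psi_L\leq1$ and $\sum_L\psi_L=1$. From \eqref{slow} and the decay of $\psi$ we get
\begin{equation}\label{psiL}
m\,\psi_L\les L,\qquad\sum_{L\in\calL}L\,\psi_L\les m .
\end{equation}

If $B$ has length $\frac1{R\rho}$ and $\mu\in B$, then $|\{\omega\in\Omega:\omega\cdot e\in B\}|\leq2m(\mu)/R$ by \eqref{weight}. So the left side of \eqref{tab1} is at most $\frac2R\sup_B(m\psi_L)$, and \eqref{tab1} follows from \eqref{psiL}.

We turn to \eqref{tab2}. By \eqref{Phi2} and the substitution $y=x-be$, for each $t$,
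\begin{equation}\label{swap}
\iint|u^{(L)}(x,t)|^2|\Phi_{\theta,\rho,\nu}(x,t)|^2\,d\nu\,dx=\frac1{2\pi}\int|u(y,t)|^2\int\beta\Big(\frac b{R\rho}\Big)^2|u^{(L)}(y+be,t)|^2\,db\,dy .
\end{equation}
Fix $y$ and $t$, and let $\phi(b)=u(y+be,t)$. Then $u^{(L)}(y+be,t)=(\psi_L(D)\phi)(b)$, where $\psi_L(D)$ is the one-dimensional Fourier multiplier with symbol $\psi_L$. Its convolution kernel is a distribution supported in $[-\frac{R\rho}4,\frac{R\rho}4]$. Consequently, for $b$ in the support of $\beta(b/(R\rho))$, we may replace $\phi$ by
\[
\phi_\gamma(b)=\gamma\Big(\frac b{R\rho}\Big)\phi(b).
\]
Plancherel's theorem and \eqref{psiL} now give
\[
\sum_LL\int\beta\Big(\frac b{R\rho}\Big)^2|u^{(L)}(y+be,t)|^2\,db\leq\sum_LL\|\psi_L(D)\phi_\gamma\|_{L^2}^2\les\int m(\mu)|\widehat{\phi_\gamma}(\mu)|^2\,d\mu .
\]
We insert this in \eqref{swap} and integrate. After renaming $R\rho$ as $\rho$ and changing variables from $\theta$ to $e$, the two terms of \eqref{weight} yield
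\begin{align*}
\mathcal M\les{}&\frac1T\int_\calT\int|u(y,t)|^2\int_{\Sp}\int_0^\infty\int\gamma(b/\rho)^2|u(y+be,t)|^2\,db\,\rho^{n-2}d\rho\,de\,dy\,dt\\
&+R\int_\Omega\int_\calT\calN_\omega\big(u(t)\otimes u(t)\big)\,dt\,d\omega .
\end{align*}
For $b>0$ we have $\int_0^\infty\gamma(b/\rho)^2\rho^{n-2}\,d\rho=Cb^{n-1}$. Hence the first term is
\[
\les T^{-1}\int_\calT\|u(t)\|_{L^2}^4\,dt\les1 .
\]
The second term is $\les R\log T$ by Lemma \ref{LE2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyP}]
Let $\ell=\log(RT)$. For $z\in E$ and for every $\theta$ and $\rho$,
\[
1\leq\lambda^{-2}|u(z)|^2\les\lambda^{-2}\ell\sum_{L\in\calL}|u^{(L)}_{\theta,\rho}(z)|^2 .
\]
We insert this inside the integral in \eqref{dec} and obtain
\[
\sum_{I\sim_RJ}\int_{E_J}|u_I|\,dz\les\lambda^{-2}\ell\sum_{I\sim_RJ}\sum_{L\in\calL}\int_{E_J}\iiint|u^{(L)}_{\theta,\rho}|^2\,|\Phi_{\theta,\rho,\nu}|\,|w^I_{\theta,\rho,\nu}|\,d\nu\,\frac{d\rho}\rho\,d\theta\,dz .
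\]
Apply the Cauchy--Schwarz inequality in all sums and integrals, with the weight $L(R\rho)^{n-1}$. Each $J$ belongs to two pairs, and $E\subset\R^n\times\calT$. Therefore
\begin{equation}\label{CS}
\sum_{I\sim_RJ}\int_{E_J}|u_I|\,dz\les\lambda^{-2}\ell\,\mathcal M^{\frac12}\mathcal F^{\frac12},
\end{equation}
where $\mathcal M$ is defined in \eqref{tab2} and
\[
\mathcal F=\sum_{I\sim_RJ}\sum_{L\in\calL}\iiint\frac{(R\rho)^{1-n}}L\Big(\int_{\R^n\times J}|u^{(L)}_{\theta,\rho}|^2|w^I_{\theta,\rho,\nu}|^2\,dz\Big)d\nu\,\frac{d\rho}\rho\,d\theta .
\]

By \eqref{tab1}, Lemma \ref{LE1} applies to $v=u^{(L)}_{\theta,\rho}$, with a constant multiple of $L$ in place of $L$. Since $R/L\leq2RT$, the inner integral is $\les L\rho\,\ell\,\|h^I_{\theta,\rho,\nu}\|_{L^2}^2$. The factor $L$ cancels, and the sum over $\calL$ costs one more factor $\ell$. Each $I$ belongs to two pairs, so \eqref{hmass} gives
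\[
\mathcal F\les\ell^2R^{1-n}\sum_I|E_I|=\ell^2R^{1-n}|E| .
\]
Together with \eqref{tab2} and \eqref{CS}, this shows that
\[
\sum_{I\sim_RJ}\int_{E_J}|u_I|\,dz\les\lambda^{-2}\ell\,(R\ell)^{\frac12}\big(\ell^2R^{1-n}|E|\big)^{\frac12}=\lambda^{-2}R^{1-\frac n2}|E|^{\frac12}\ell^{\frac52}.
\]
This is \eqref{keyE}, and the proof of Theorem \ref{mainT} is complete.
\end{proof}

\end{document}
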